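\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\kP}{\mathfrak{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
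\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title{Chebyshev's problem over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mO$ be a ring of $S$-integers in a number field or a global function field $K$, and let $f\in\mO[t]$ be irreducible over $K$, of degree $d\geq2$. Suppose that $n$ runs over a box in $\mO$ with about $x$ elements. We prove that the values $f(n)$ have level of distribution beyond $x$ along a dense family of factorable moduli. The gain is a power of $x$ that depends only on $d$. There is no condition on the Galois group, the class number or the field of constants, and $f$ may be inseparable. We deduce that:
\begin{enumerate}[leftmargin=*]
\item a positive proportion of the $f(n)$ have a prime ideal factor of norm greater than $x^{1+c}$, where $c=d^{-27d^2}$,
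\item a positive proportion have no prime ideal factor of norm greater than $x^{d-1-c}$, and
\item if $K$ is a number field of degree $r$, then the norm of $f$, viewed as an integer polynomial in $r$ variables of size $N$, often has a prime factor greater than $N^{r(1+c/2)}$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Large prime factors of polynomial values}

Let $f\in\Z[t]$ be irreducible of degree $d\geq 2$, and let $P_x$ be the greatest prime factor of $f(1)f(2)\cdots f(x)$. Chebyshev found that $P_x/x\to\infty$ when $f(t)=t^2+1$, and Nagell \cite{Nagell} proved this for every $f$. Chebyshev's problem asks for a power gain, that is, for a constant $c>0$ such that
\begin{equation}\label{eqn:goal}
P_x>x^{1+c}
\end{equation}
for all large $x$. The difficulty is that one must count solutions $n\leq x$ to $f(n)\equiv0\pmod m$ when $m$ is larger than $x$.

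For general $f$, the work of Erd\H{o}s \cite{Erdos} and Erd\H{o}s and Schinzel \cite{ES} led to Tenenbaum's bound \cite{Tenenbaum}
\[
P_x>x\exp\big((\log x)^{2-\log4-o(1)}\big).
\]
Hooley \cite{Hooley67} obtained \eqref{eqn:goal} in degree $2$, where the exponent has since been raised by spectral methods (see \cite{DI,Merikoski}, for example). Heath-Brown \cite{HB01} proved \eqref{eqn:goal} for $t^3+2$. His method was extended to families of quartics by Dartyge \cite{Dartyge}, de la Bret\`eche \cite{dlB}, and Dartyge and Maynard \cite{DM}, and to all monic cubics by Ermoshin \cite{Ermoshin}. The recent preprint \cite{Explicit} treats integer polynomials of arbitrary degree.

The same question arises over every global field, and it does not reduce to the rational case by restricting the variable. In a number field of degree $r$, a box of side $N$ contains $x\asymp N^r$ integers. Chebyshev's elementary argument already gives prime ideal factors of norm about $N^r$. Taking norms and restricting to rational integers gives primes of size only $N^{1+c}$. Over $\F_q[T]$, Entin \cite{Entin} has given lower bounds for the greatest prime divisor of an individual value. Sawin and Shusterman \cite{SS,SS2} have proved very strong results by geometric methods, including the quadratic Bateman--Horn conjecture, provided that $q$ is large enough. We know of no analogue of \eqref{eqn:goal} for general $f$ over a number field other than $\Q$, or over a ring such as $\F_2[T]$.

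We prove such an analogue over all global fields. Let $K$ be a global field, and let $S$ be a finite nonempty set of places that contains the archimedean ones. Write $\mO$ for the ring of $S$-integers, $\N$ for the absolute norm of its ideals, and $K_S=\prod_{v\in S}K_v$. We normalize $|\cdot|_v$ to be the factor by which multiplication scales Haar measure on $K_v$. For $a\in K_S^\times$, put
\[
|a|=\prod_{v\in S}|a_v|_v,\qquad B(a)=\{n\in\mO\colon |n|_v\leq|a_v|_v\text{ for all }v\in S\}.
\]
Then $\#B(a)\asymp|a|$ when $|a|\geq1$, and $|n|=\N(n\mO)$ for $n\in K^\times$. For nonzero $m\in\mO$, let $P^+(m)$ be the largest norm of a prime ideal dividing $m$, with $P^+(m)=1$ if $m$ is a unit.

\begin{theorem}\label{thm:main}
Let $f\in\mO[t]$ be irreducible over $K$, of degree $d\geq2$, and put $c_d=d^{-27d^2}$. Let $a\in K_S^\times$ and $x=|a|$. If $\min_{v\in S}|a_v|_v$ is sufficiently large in terms of $K$, $S$ and $f$, then
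\[
\#\{n\in B(a)\colon P^+(f(n))>x^{1+c_d}\}\geq c_d\,\#B(a).
\]
\end{theorem}

\begin{remark}
Both the exponent and the proportion are independent of $K$, $S$ and the coefficients of $f$. In particular, they do not decay as $[K:\Q]$ grows, and they are valid when the field of constants is $\F_2$. The sides of the box may tend to infinity at unrelated rates.
\end{remark}

\begin{remark}
We claim no novelty for $\mO=\Z$, for which we refer to \cite{Explicit}. The contribution of this paper is the extension to the other global fields, with the uniformity just described. We have not optimized $c_d$, and Theorem \ref{thm:main} is far from the expected truth, namely that prime factors of norm $x^{d-o(1)}$ occur.
\end{remark}

\subsection{Large divisors and smooth values}

Theorem \ref{thm:main} rests on the existence of divisors of $f(n)$ that are larger than $x$ but have only small prime factors. We obtain these from a bilinear estimate, Theorem \ref{thm:bilinear}, which is the technical core of the paper.

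\begin{theorem}\label{thm:divisor}
Under the hypotheses of Theorem \ref{thm:main}, there are at least $d^{-26d^2}\#B(a)$ elements $n\in B(a)$ for which $f(n)$ is divisible by a squarefree ideal $\km$ such that
\[
\N\km\geq x^{1+d^{-6d^2}}\qquad\text{and}\qquad \N\kp\leq x^{1/2}\ \text{ for every prime }\kp\mid\km.
\]
\end{theorem}

Since $|f(n)|\ll x^d$ on $B(a)$, the cofactor of such a divisor has norm $O(x^{d-1-d^{-6d^2}})$. This gives the following statement on smooth values.

\begin{corollary}\label{cor:smooth}
Under the hypotheses of Theorem \ref{thm:main}, at least $c_d\,\#B(a)$ elements $n\in B(a)$ satisfy $P^+(f(n))\leq x^{d-1-c_d}$.
\end{corollary}

\subsection{Integer polynomials in several variables}

The proof of Theorem \ref{thm:main} also produces large rational primes. We thus obtain integer polynomials, in any number of variables, whose values often have a prime factor that exceeds the number of arguments by a power.

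\begin{corollary}\label{cor:norm}
Let $K$ be a number field with ring of integers $\mO$ and integral basis $\omega_1,\ldots,\omega_r$. Let $f\in\mO[t]$ be irreducible over $K$, of degree $d\geq2$, and put
\[
F(n_1,\ldots,n_r)=\N_{K/\Q}f(n_1\omega_1+\cdots+n_r\omega_r).
\]
For large $N$, there are $\gg N^r$ integer points in $[-N,N]^r$ at which $F$ has a prime factor greater than $N^{r(1+c_d/2)}$.
\end{corollary}

For instance, take $K=\Q(i)$ and $f(t)=t^3+2$. We find a constant $c>0$ such that
\[
(n_1^2+n_2^2)^3+4n_1^3-12n_1n_2^2+4
\]
has a prime factor greater than $N^{2+c}$ for a positive proportion of the pairs with $|n_1|,|n_2|\leq N$.

\begin{remark}
Our method does not reach general polynomials in several variables. In particular, we have not been able to obtain the bound $N^{2+c}$ for irreducible binary forms of even degree $d\geq4$.
\end{remark}

\subsection*{Notation}
Implied constants may depend on $K$, $S$ and $f$, on the integer $J$ below, and on any test functions and compact sets that have been fixed. The letters $\kp,\kq,\kr$ denote nonzero prime ideals of $\mO$. We write $v_\kp$ for the valuation and $\mO_\kp$ for the completion at $\kp$. For $u\in K_S$, we put $\|u\|=\max_{v\in S}|u_v|_v$. The symbol $\E$ denotes an average over a finite set, and
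\[
D=d(d-1)/2.
\]

\subsection*{Structure of paper}
Section \ref{sec:outline} describes the argument and its antecedents. Section \ref{sec:prelim} collects what we need about global fields. In Section \ref{sec:sieve}, we prove a large sieve inequality for short sums, and in Section \ref{sec:bilinear} we use it to prove Theorem \ref{thm:bilinear}. Theorem \ref{thm:divisor} is proved in Section \ref{sec:divisor}, and Theorem \ref{thm:main} and Corollary \ref{cor:norm} in Section \ref{sec:main}.

\section{Informal outline}\label{sec:outline}

This section is not used in the proofs. Let $\theta$ be a root of $f$, and let $L=K(\theta)$. For the moment, take $\mO=\Z$, and write $e(z)=e^{2\pi iz}$.

\subsection{Previous work on Chebyshev's problem}
The part of $f(n)$ composed of primes up to $x$ has average logarithm about $\log x$. The larger primes must therefore contribute $(d-1)\log x$ on average. Suppose that a positive proportion of the $f(n)$ have an $x$-smooth divisor $m>x^{1+\delta}$. These values have room for only $d-2$ large primes, so some large primes must exceed $x^{1+c}$. This deduction goes back to Erd\H{o}s \cite{Erdos}, and we use it in the form given by Heath-Brown \cite{HB01}.

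To find the divisors $m$, one needs a power saving in sums of $e(h\mu/m)$ over roots $\mu$ of $f$ modulo $m$. Hooley's general equidistribution theorem \cite{Hooley64} saves only a power of the logarithm. In \cite{Hooley78,HB01,Dartyge,DM}, one writes $m=\N_{L/\Q}(\xi+t)$ with $\xi\in L$ fixed and $t\in\Z$ of size $X=m^{1/d}$. Reciprocity turns $e(h\mu/m)$ into the exponential of a rational function of $t$. Its modulus is essentially the index $I$ of $\Z[\xi]$, which has size $X^D$ and does not depend on $t$. In \cite{HB01,Dartyge,DM}, one arranges for $I$ to factor suitably, so that the $q$-analogue of van der Corput's method \cite{HB78,GR} applies. This is the step that restricts the degree and the Galois group.

\subsection{Our argument}

\subsubsection{Removing the index}
We use moduli $m=p\ell$, where $p\approx X^d$ is prime and $\ell$ is a product of $O(d^2)$ primes below $X^{1/2}$. Moduli of this shape also appear in \cite{Explicit}, and we claim no priority for their use. Only $p$ is parametrized, as $p=k(t)=\N_{L/\Q}(\xi+t)$. After reciprocity, the phase is a product of a factor modulo $I$ and a factor modulo $\ell$. The first depends on $\ell$ only through its residue class modulo $I$.

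We take $\ell$ much larger than $I$ and fix this class. The factor modulo $I$ then disappears when we apply the Cauchy--Schwarz inequality in $t$. This is a form of conductor lowering, in the spirit of Munshi \cite{Munshi}. What remains is a Gram matrix whose entries are short sums to the smooth moduli $\ell\ell'$. These have cancellation because the rational function modulo each prime factor of $\ell$ has a pole, which is where we use $d\geq2$.

\subsubsection{Uniformity in the field}
For general $K$, we let $t$ run over a box in $\mO$, so that savings are powers of the volume of the box. We arrange the van der Corput step so that every shift runs over a complete residue system. There are then no boundary terms, whose size would depend on $[K:\Q]$. The short sum is bounded directly by a Gowers norm on a finite field, of the type studied by Fouvry, Kowalski and Michel \cite{FKM}.

\subsubsection{Units, class groups and the places in $S$}
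Ideals need not have generators. Also, an index of large norm may be very small at one place of $S$, and then reciprocity introduces a rapidly oscillating factor. We deal with both points at once. Inside each prime ideal of $L$, we choose an element that is close to a scalar multiple of $\theta$ at every place above $S$. It generates the prime up to an ideal of bounded norm, and its index has the expected size at each place of $S$.

\subsubsection{Positive characteristic}
In characteristic $p$, a pole does not guarantee cancellation, because of Artin--Schreier functions. When $f$ is inseparable, the denominator $k(t)$ is even a polynomial in $t^p$. We show in Lemma \ref{lem:pole} that our rational function nevertheless has a pole of order prime to $p$.

\section{Properties of global fields}\label{sec:prelim}

We refer to \cite{Weil} for harmonic analysis on global fields. By a \emph{test function} we mean a Schwartz--Bruhat function on $K_S$.

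\subsection{Counting in boxes}
Normalize Haar measure on $K_S$ so that $\mO$ has covolume $1$. Fix a nontrivial character $\psi=\prod_v\psi_v$ of the adeles that is trivial on $K$, and put $\psi_S=\prod_{v\in S}\psi_v$. Thus
\begin{equation}\label{eqn:reciprocity}
\psi_S(z)\prod_{\kp}\psi_\kp(z)=1\qquad(z\in K).
\end{equation}
Let $\mO^*$ be the fractional ideal of those $h\in K$ with $\psi_\kp(h\mO_\kp)=1$ for all $\kp$. For a test function $W$, put $\widehat W(y)=\int W(u)\psi_S(uy)\,du$. If $\ka$ is a fractional ideal, $b\in K_S^\times$ and $u\in K_S$, then Poisson summation gives
\begin{equation}\label{eqn:poisson}
\sum_{n\in\ka}W\Big(\frac{u+n}{b}\Big)=\frac{|b|}{\N\ka}\sum_{h\in\ka^{-1}\mO^*}\widehat W(bh)\psi_S(-hu).
\end{equation}

\begin{lemma}\label{lem:count}
Fix a compact set $\Omega\subset K_S$ and a test function $V$. The following hold uniformly for fractional ideals $\ka$, for $b\in K_S^\times$, and for $u\in K_S$.
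\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\#(\ka\cap(u+b\Omega))\ll1+|b|/\N\ka$.
\item For $R,A\geq1$, we have $\sum_{n\in\ka,\ \|n/b\|\geq R}|V(n/b)|\ll_AR^{-A}(1+|b|/\N\ka)$.
\item If the boundary of $\Omega$ has measure zero, then $\#(\ka\cap(u+b\Omega))=(\vol\Omega+o(1))|b|/\N\ka$ as $|b|/\N\ka\to\infty$.
\end{enumerate}
In particular, if $U\subset K_S$ is open and nonempty, then $u+bU$ meets $\ka$ once $|b|/\N\ka$ is sufficiently large in terms of $U$.
\end{lemma}

\begin{proof}
Every nonzero $n\in\ka$ has $|n|\geq\N\ka$. By subdividing one coordinate, we can cover $u+b\Omega$ with $O(1+|b|/\N\ka)$ sets in each of which all differences $z$ satisfy $|z|<\N\ka$. This proves (i). It follows that $O(R^{\#S}(1+|b|/\N\ka))$ elements $n\in\ka$ have $\|n/b\|\leq R$, and a dyadic decomposition gives (ii).

For (iii), note that a nonzero frequency $h$ in \eqref{eqn:poisson} satisfies $\|bh\|^{\#S}\geq|bh|\gg|b|/\N\ka$. By (ii), the right side of \eqref{eqn:poisson} is $(\widehat W(0)+o(1))|b|/\N\ka$. Now approximate the indicator function of $\Omega$ from above and below by test functions.
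\end{proof}

The next lemma separates variables in the weights that come from \eqref{eqn:poisson}.

\begin{lemma}\label{lem:separate}
Fix a test function $V$ and compact sets $\Omega\subset K_S^\times$ and $\Omega'\subset K_S$. For each $Z\in K_S$, there is a complex measure $\sigma_Z$ on the set of pairs $(\chi,\chi')$ of unitary characters of $K_S^\times$ and $K_S$ such that
\[
V(Zy)\psi_S(-Zyw)=\int\chi(y)\chi'(w)\,d\sigma_Z(\chi,\chi')\qquad(y\in\Omega,\ w\in\Omega').
\]
The total variation of $\sigma_Z$ is $O(1)$, uniformly in $Z$.
\end{lemma}

\begin{proof}
Multiply the left side by a fixed smooth compactly supported function on $K_S^\times\times K_S$ that equals $1$ on $\Omega\times\Omega'$. Each archimedean derivative introduces polynomial factors in $Zy$. These are absorbed by the rapid decay of $V$ and its derivatives, so all archimedean derivatives are bounded uniformly in $Z$. At the non-archimedean places, $V$ is locally constant and compactly supported. Hence the product is invariant under a compact open subgroup of the non-archimedean part of $K_S^\times\times K_S$ that does not depend on $Z$. Its Fourier transform on $K_S^\times\times K_S$ therefore has bounded $L^1$ norm, and the lemma follows by Fourier inversion.
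\end{proof}

\subsection{Roots and prime ideals}
From now on, $f$ is as in Theorem \ref{thm:main}. Let $L=K(\theta)$ with $f(\theta)=0$, and let $\mO_L$ be the integral closure of $\mO$ in $L$. The ring $\mO_L$ is a finitely generated $\mO$-module, and $L_S=L\otimes_KK_S$ is the product of the completions of $L$ at the places above $S$. For global fields, these facts hold whether or not $L/K$ is separable. Thus Lemma \ref{lem:count} also applies to ideals of $\mO_L$ inside $L_S$. An element $\tau\in K_S^\times$ scales Haar measure on $L_S$ by $|\tau|^d$.

Fix a nonzero $m_0\in\mO$ with $m_0\mO_L\subset\bigoplus_{j<d}\mO\theta^j$. Write $f(t)=f_0(t^e)$, where $f_0$ is separable and $e$ is $1$ or a power of the characteristic. We call $\kp$ \emph{good} if $v_\kp(\mO^*)=0$ and $\kp$ divides none of $m_0$, the leading coefficient of $f$, and the discriminant of $f_0$. All but finitely many primes are good. At a good prime, the rings $\mO_L$ and $\mO[t]/(f)$ have the same localization.

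A \emph{root} is a pair $(\km,\mu)$, where $\km$ is a nonzero ideal of $\mO$ and $\mu\in\mO/\km$ satisfies $f(\mu)=0$. Let $\varrho(\km)$ be the number of roots with modulus $\km$. For good $\kp$, the roots $(\kp,\mu)$ correspond bijectively to the primes $\kP$ of $\mO_L$ above $\kp$ with $\N\kP=\N\kp$, through the congruence $\theta\equiv\mu\pmod\kP$. Mertens' theorem for $L$ (see \cite{Rosen}) therefore gives
\begin{equation}\label{eqn:mertens}
\sum_{\N\kp\leq z}\frac{\varrho(\kp)\log\N\kp}{\N\kp}=\log z+O(1)\qquad(z\geq2).
\end{equation}
We also use that $\mO$ has $O(z)$ ideals, and $O(z/\log z)$ prime ideals, of norm at most $z$.

\begin{lemma}\label{lem:powers}
Let $j\geq1$. If $\kp$ is good, then $\varrho(\kp^j)\leq d$. For any $\kp$, let $j_0$ be the valuation of the leading coefficient of $f$. If $j>j_0$, then the $n\in\mO$ with $\kp^j\mid f(n)$ lie in at most $d$ classes modulo $\kp^{\lceil(j-j_0)/d\rceil}$.
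\end{lemma}

\begin{proof}
For good $\kp$, a root modulo $\kp^j$ gives a surjection $\mO_L\to\mO/\kp^j$, whose kernel determines the root. The target is a local ring of length $j$, so the kernel is $\kP^j$ for one of the at most $d$ primes $\kP$ above $\kp$. For the second claim, factor $f$ over an algebraic closure of $K_\kp$. If $v_\kp(f(n))\geq j$, then $v_\kp(n-\theta')\geq(j-j_0)/d$ for one of its roots $\theta'$.
\end{proof}

\subsection{The index and a rational function}\label{subsec:index}
For $\xi$ in $L$ or $L_S$, let $\Delta(\xi)$ be the determinant of $1,\xi,\ldots,\xi^{d-1}$ with respect to the basis $1,\theta,\ldots,\theta^{d-1}$. This is a form of degree $D$ in the coordinates of $\xi$, and $\Delta(\theta)=1$.

Let $\xi\in\mO_L$ satisfy $\Delta(\xi)\neq0$. We define $I\in\mO$, $k\in\mO[t]$ and $G\in K[t]$ by
\begin{equation}\label{eqn:IkG}
I=m_0^d\Delta(\xi),\qquad k(t)=\N_{L/K}(\xi+t),\qquad G(-\xi)=\theta,\qquad\deg G<d.
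\end{equation}
By Cramer's rule, $IG\in\mO[t]$. Note that $k$ is the minimal polynomial of $-\xi$.

\begin{lemma}\label{lem:pole}
Let $(\kq,\nu)$ be a root, where $\kq$ is good and $\kq\nmid I$. Put $\F=\mO/\kq$. Then
\[
\frac{\nu-G(t)}{k(t)}\in\F(t)
\]
has a pole in $\overline\F$ whose order is prime to the characteristic of $\F$.
\end{lemma}

\begin{proof}
Since $\kq\nmid I$, the powers $1,\xi,\ldots,\xi^{d-1}$ form a basis of $\mO_L/\kq\mO_L$. Hence there is an isomorphism
\[
\F[z]/(f(z))\longrightarrow\F[t]/(k(t)),\qquad z\longmapsto G(t).
\]
If $e=1$, then $f$ has $d$ distinct roots in $\overline\F$. So does $k$, and $G$ maps the roots of $k$ bijectively to those of $f$. The numerator $\nu-G$ vanishes at only one of them, which leaves $d-1\geq1$ simple poles.

If $e>1$, then $\nu$ is a root of $f$ of multiplicity exactly $e$. The local factor $\F[z]/(z-\nu)^e$ corresponds to a local factor $\F[t]/(t-t_0)^e$, where $t_0$ is a root of $k$ of multiplicity $e$. The element $z-\nu$ generates the maximal ideal, and $e\geq2$, so $G-\nu$ has a simple zero at $t_0$. Thus $t_0$ is a pole of order $e-1$, which is prime to the characteristic.
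\end{proof}

\section{A large sieve for short sums}\label{sec:sieve}

\begin{definition}\label{def:oscillating}
Let $\F=\mO/\kq$. A function $\phi\colon\F\to\mathbb C$ with $|\phi|\leq1$ is \emph{oscillating} if $\phi(t)=\chi(R(t))$ for all but at most $d$ values of $t$. Here $\chi$ is a nontrivial additive character of $\F$, and $R\in\F(t)$ has degree at most $d$ and has a pole in $\overline\F$ of order prime to the characteristic. We also regard $\phi$ as a function on $\mO$.
\end{definition}

Let $\mathcal C$ denote complex conjugation. The Gowers norms on $\F$ are defined by
\[
\|\phi\|_{U^s}^{2^s}=\E_{t\in\F}\,\E_{h\in\F^s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\phi(t+\omega\cdot h).
\]
Sharper bounds over prime fields are given in \cite{FKM}, but the following simple one is enough.

\begin{lemma}\label{lem:gowers}
If $\phi$ is oscillating modulo $\kq$ and $s\geq1$, then $\|\phi\|_{U^s}^{2^s}\ll_s\N\kq^{-1/2}$.
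\end{lemma}

\begin{proof}
Let $t_0$ be the pole in Definition \ref{def:oscillating}. For all but $O_s(\N\kq^{s-1})$ vectors $h$, none of the points $t_0+\omega\cdot h$ with $\omega\neq0$ is a pole of $R$. For these $h$, the function
\[
R_h(t)=\sum_\omega(-1)^{|\omega|}R(t+\omega\cdot h)
\]
has degree at most $2^sd$, and has a pole at $t_0$ of order prime to the characteristic $p$. No nonzero scalar multiple of $R_h$ can then have the form $H^p-H$ with $H\in\overline\F(t)$. By Weil's bound (see \cite{MM}), the sum of $\chi(R_h(t))$ over the non-poles $t\in\F$ is $O_s(\N\kq^{1/2})$. We estimate the remaining $h$, and the $O_s(1)$ exceptional $t$ for each $h$, trivially.
\end{proof}

Next is a version of the $q$-analogue of van der Corput's method \cite{HB78,GR} over $\mO$.

\begin{lemma}\label{lem:vdc}
Fix $s\geq2$ and a compactly supported test function $V$. Let $X\geq1$, and let $\tau\in K_S^\times$ satisfy $|\tau|\asymp X$. Let $\kq_0,\ldots,\kq_s$ be distinct primes of norm at most $X^{1/2}$, and let $\phi_j$ be a function on $\mO/\kq_j$ with $|\phi_j|\leq1$. Then
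\[
\sum_{t\in\mO}V(t/\tau)\prod_{j=0}^s\phi_j(t)\ll_sX\|\phi_0\|_{U^s}.
\]
\end{lemma}

\begin{proof}
For $1\leq j\leq s$, we have $\N(\kq_0\kq_j)\leq X$. By the Chinese remainder theorem and Lemma \ref{lem:count}, there is a fixed compact set $\Omega$ such that $\kq_j\cap\tau\Omega$ contains a complete residue system $H_j$ modulo $\kq_0$. Replace $t$ by $t+h_1+\cdots+h_s$ and average over $h_j\in H_j$. By Lemma \ref{lem:count}(i), only $O_s(X)$ values of $t$ now contribute.

Fix one such $t$, and expand $V$ by Fourier inversion. As $\widehat V$ is integrable, it suffices to show that for every additive character $\chi'$ of $K_S$,
\[
\Big|\E_{h_1,\ldots,h_s}\,\phi_0(t+h_1+\cdots+h_s)\prod_{j=1}^s\chi'(h_j)\phi_j(t+h_1+\cdots+h_s)\Big|\leq\|\phi_0\|_{U^s}.
\]
The factor involving $\phi_j$ does not depend on $h_j$. Since $s\geq2$, each factor $\chi'(h_j)$ is also independent of at least one variable. The product over $j$ thus has the form $u_1\cdots u_s$, where $|u_j|\leq1$ and $u_j$ does not depend on $h_j$. We apply the Cauchy--Schwarz inequality $s$ times, removing $u_j$ and doubling $h_j$ at the $j$-th step. This bounds the $2^s$-th power of the left side by
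\[
\E_{h_j^{(0)},h_j^{(1)}\in H_j}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\phi_0\big(t+h_1^{(\omega_1)}+\cdots+h_s^{(\omega_s)}\big).
\]
This equals $\|\phi_0\|_{U^s}^{2^s}$, because each $H_j$ is a complete residue system modulo $\kq_0$.
\end{proof}

For an integer $J\geq2$, we put
\begin{equation}\label{eqn:eta}
\eta=\eta_J=2^{-2J-4}.
\end{equation}

\begin{proposition}\label{prop:sieve}
Fix $J\geq2$ and a compact set $\Omega\subset K_S$, and let $|\tau|\asymp X\geq1$. Let $(\Phi_i)_{i\in\mathcal I}$ be a finite family of functions on $\mO$. Suppose that each $\Phi_i$ is a product of $J$ oscillating functions, to distinct prime moduli with norms in $[X^{1/4},X^{1/2}]$. Suppose also that each index shares a prime modulus with at most $m$ indices, itself included. Then for all complex numbers $\gamma_i$,
\[
\sum_{t\in\mO\cap\tau\Omega}\Big|\sum_{i\in\mathcal I}\gamma_i\Phi_i(t)\Big|^2\ll X\big(m+X^{-4\eta}\#\mathcal I\big)\sum_{i\in\mathcal I}|\gamma_i|^2.
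\]
\end{proposition}

\begin{proof}
Insert a weight $V(t/\tau)$, where $V$ is a nonnegative compactly supported test function with $V\geq1$ on $\Omega$, and expand the square. The sum $\sum_tV(t/\tau)\Phi_i(t)\overline{\Phi_{i'}(t)}$ is always $O(X)$. If $i$ and $i'$ share no prime, then Lemmas \ref{lem:gowers} and \ref{lem:vdc} with $s=2J-1$ show that it is
\[
\ll X(X^{-1/8})^{2^{1-2J}}=X^{1-4\eta}.
\]
The result follows from $2|\gamma_i\gamma_{i'}|\leq|\gamma_i|^2+|\gamma_{i'}|^2$.
\end{proof}

\section{A bilinear estimate for roots of congruences}\label{sec:bilinear}

In the following theorem, the moduli $\kp\kl$ may have norm as large as $xX^\eta$.

\begin{theorem}\label{thm:bilinear}
Fix $J\geq2$ and a test function $W$, and let $\eta$ be as in \eqref{eqn:eta}. Let $a\in K_S^\times$ satisfy $|a_v|_v\geq1$ for all $v\in S$, and put $x=|a|$. Let $X$ be sufficiently large, and suppose that
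\[
Y\geq X^{D+1},\qquad X^dY\leq xX^\eta.
\]
Let $\mathcal A$ be a set of roots $(\kp,\mu)$ with $\kp$ prime and $X^d\leq\N\kp<2X^d$. Let $\mathcal B$ be a set of roots $(\kl,\nu)$ with $Y\leq\N\kl<2Y$, where each $\kl$ is a product of $J$ distinct primes with norms in $[X^{1/4},X^{1/2}]$. If $|\beta|\leq1$ on $\mathcal A$ and $|\gamma|\leq1$ on $\mathcal B$, then
\[
\sum_{(\kp,\mu)\in\mathcal A}\ \sum_{(\kl,\nu)\in\mathcal B}\beta(\kp,\mu)\gamma(\kl,\nu)\Bigg(\sum_{\substack{n\equiv\mu\ (\mathrm{mod}\ \kp)\\ n\equiv\nu\ (\mathrm{mod}\ \kl)}}W\Big(\frac na\Big)-\frac{\widehat W(0)\,x}{\N(\kp\kl)}\Bigg)\ll xX^{-\eta/2}.
\]
\end{theorem}

\begin{proof}
As $X$ is large, all primes that occur in $\mathcal A$ and $\mathcal B$ are good. We have $\#\mathcal A\ll X^d$ and $\#\mathcal B\ll Y$, and $\kp\nmid\kl$ for every pair.

\smallskip
\emph{Step 1: Replacing ideals by elements.}
Fix a relatively compact open neighborhood $U$ of $\theta$ in $L_S$, so small that $\N_{L/K}$ and $\Delta$ map its closure into $K_S^\times$. Choose $\tau\in K_S^\times$ with $|\tau|\asymp X$ and with $|\tau|/X$ sufficiently large. For $(\kp,\mu)\in\mathcal A$, let $\kP$ be the corresponding prime of $\mO_L$. By Lemma \ref{lem:count} for $L$, we can choose
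\[
\alpha=\alpha(\kp,\mu)\in\kP\cap\tau U.
\]
Put $k_\alpha=\N_{L/K}\alpha$. Then $k_\alpha/\tau^d$ lies in a fixed compact subset of $K_S^\times$, so $k_\alpha\mO=\kp\kc$ for an integral ideal $\kc$ with $\N\kc\ll1$. Since $\kP$ is the only prime factor of $\alpha$ of large norm, $\alpha$ determines $(\kp,\mu)$.

In the same way, choose $\tau'\in K_S^\times$ with $|\tau'|\asymp Y$, and for each $\kl$ an element $\ell\in\kl$ such that $\ell/\tau'$ lies in a fixed compact subset of $K_S^\times$. Then $\ell\mO=\kl\kb$ with $\N\kb\ll1$, and $\ell$ determines $\kl$. There are $O(1)$ possibilities for $\kb$ and $\kc$. After splitting $\mathcal A$ and $\mathcal B$ accordingly, we may assume that both ideals are fixed. They are coprime to every $\kp$ and $\kl$.

\smallskip
\emph{Step 2: Poisson summation.}
By \eqref{eqn:reciprocity} and \eqref{eqn:poisson}, the expression in parentheses in the theorem equals
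\begin{equation}\label{eqn:dual}
\frac{x}{\N(\kp\kl)}\sum_{\substack{g\in\kb\kc\mO^*\\ g\neq0}}\widehat W(ah)\,\psi_\kp(h\mu)\prod_{\kq\mid\kl}\psi_\kq(h\nu),\qquad h=\frac{g}{k_\alpha\ell}\in(\kp\kl)^{-1}\mO^*.
\end{equation}
Write
\[
ah=Zy,\qquad Z=\frac{ag}{\tau^d\tau'},\qquad y=\frac{\tau^d}{k_\alpha}\cdot\frac{\tau'}{\ell}.
\]
Here $y$ lies in a fixed compact subset of $K_S^\times$, and $|\tau^d\tau'/a|\ll X^\eta$. By Lemma \ref{lem:count}(ii), the terms with $\|Z\|>X^{\eta/(2\#S)}$ contribute $O(x/X)$ in total. By Lemma \ref{lem:count}(i), there remain $O(X^{3\eta/2})$ values of $g$. Each has $|g|\ll X^{3\eta/2}$, and hence $v_\kq(g)=0$ whenever $\N\kq\geq X^{1/4}$.

Fix one such $g$. Absorb the bounded factors $X^d/\N\kp$ and $Y/\N\kl$ into $\beta$ and $\gamma$. It suffices to prove that
\begin{equation}\label{eqn:weyl}
\sum_{(\kp,\mu)}\sum_{(\kl,\nu)}\beta(\kp,\mu)\gamma(\kl,\nu)\,\widehat W(Zy)\,\psi_\kp(h\mu)\prod_{\kq\mid\kl}\psi_\kq(h\nu)\ll X^{d-2\eta}Y.
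\end{equation}

\smallskip
\emph{Step 3: Restriction to a line.}
Partition the elements $\alpha$ according to their cosets modulo $\mO$. Let $\Pi=\{u\in K_S\colon\|u\|\leq1\}$. By Lemma \ref{lem:count}, a coset of $\mO$ in $\mO_L$ that meets $\tau U$ has $\gg X$ points in $\tau(U+\Pi)$, while $\mO_L$ has $O(X^d)$ points there. So $O(X^{d-1})$ cosets occur. We shall show that each contributes $O(X^{1-2\eta}Y)$ to \eqref{eqn:weyl}.

Fix a coset and a representative $\xi\in\tau U$. The elements $\alpha$ in it have the form $\xi+t$ with $t\in\mO\cap\tau\Omega$, for a fixed compact set $\Omega\subset K_S$. There are $O(X)$ of them. Define $I$, $k$ and $G$ by \eqref{eqn:IkG}, so that $k_\alpha=k(t)$. Our choice of $U$ gives
\[
|I|\asymp X^D.
\]
We also claim that
\begin{equation}\label{eqn:Gbound}
\|G(t)\|\ll1\qquad\text{whenever }\alpha=\xi+t\in\tau U.
\end{equation}
Indeed, $\theta=G(t-\alpha)$, so $G(t)$ is the coefficient of $1$ when $\theta$ is written in the basis $1,\alpha,\ldots,\alpha^{d-1}$. This coefficient is unchanged if $\alpha$ is replaced by $\alpha/\tau$. It is a continuous function on the closure of $U$, because $\Delta$ is invertible there.

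The element $I$ has $O(1)$ prime factors of norm at least $X^{1/4}$. Hence the terms with $\kp\mid I$ contribute $O(Y)$, and those in which $\kl$ is not coprime to $I$ contribute $O(X^{3/4}Y)$. Both bounds are acceptable, so we may assume that $\kp$ and $\kl$ are coprime to $I$.

\smallskip
\emph{Step 4: Reciprocity.}
Since $t\equiv-\xi\pmod\kP$ and $\kp\nmid I$, we have $G(t)\equiv\theta\equiv\mu\pmod\kP$. Therefore $\psi_\kp(h\mu)=\psi_\kp(hG(t))$. If $\kr\nmid\kp\kl I$, then $hG(t)\in\mO^*\mO_\kr$, so $\psi_\kr(hG(t))=1$. Applying \eqref{eqn:reciprocity} to $z=hG(t)$, we obtain
\begin{equation}\label{eqn:factor}
\psi_\kp(h\mu)\prod_{\kq\mid\kl}\psi_\kq(h\nu)=\psi_S(-hG(t))\,\Psi_\ell(t)\,\Phi_{\kl,\nu}(t),
\end{equation}
where
\[
\Psi_\ell(t)=\prod_{\kr\mid I}\psi_\kr\Big(-\frac{gG(t)}{k(t)\ell}\Big),\qquad
\Phi_{\kl,\nu}(t)=\prod_{\kq\mid\kl}\psi_\kq\Big(\frac g\ell\cdot\frac{\nu-G(t)}{k(t)}\Big).
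\]
We consider the three factors in \eqref{eqn:factor} in turn.

For the first, put $w=G(t)/a$. By \eqref{eqn:Gbound}, $w$ lies in a fixed compact set, and
\[
\widehat W(Zy)\psi_S(-hG(t))=\widehat W(Zy)\psi_S(-Zyw).
\]
By Lemma \ref{lem:separate}, we may replace this by $\chi(y)\chi'(w)$ at the cost of a bounded factor. The latter is a function of $t$ times a function of $\ell$, both of modulus $1$, and we absorb them into $\beta$ and $\gamma$.

The second factor depends on $\ell$ only through its class modulo $I\kb$. To see this, let $\ell'$ be another of our elements with $\ell'\equiv\ell\pmod{I\kb}$, and let $\kr\mid I$. Then $v_\kr(\ell')=v_\kr(\kb)$, so $(\ell'-\ell)/\ell'\in I\mO_\kr$. Since $h\in\mO^*\mO_\kr$ and $IG(t)\in\mO$, we get
\[
\frac{gG(t)}{k(t)\ell}-\frac{gG(t)}{k(t)\ell'}=h\cdot\frac{\ell'-\ell}{\ell'}\cdot G(t)\in\mO^*\mO_\kr.
\]
Thus $\Psi_\ell(t)=\Psi_{\ell'}(t)$.

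We extend the third factor to all $t\in\mO$ by defining its $\kq$-component to be $0$ when $\kq\mid k(t)$. This does not affect the values of $t$ that occur in our sum, for which $k(t)\mO=\kp\kc$. Since $v_\kq(g/\ell)=-1$, the map $u\mapsto\psi_\kq(gu/\ell)$ is a nontrivial character of $\mO/\kq$. By Lemma \ref{lem:pole}, $\Phi_{\kl,\nu}$ is therefore a product of $J$ oscillating functions.

\smallskip
\emph{Step 5: The large sieve.}
The elements $\ell$ lie in $\kb$, so they occupy at most $|I|$ classes modulo $I\kb$. Let $\mathcal I$ be the set of pairs $(\kl,\nu)$ that belong to one class. Each $\ell$ occurs for at most $d^J$ pairs, and $Y/|I|\gg X$. Lemma \ref{lem:count}(i) gives $\#\mathcal I\ll Y/|I|$. It also shows that any one prime $\kq$ divides $\kl$ for
\[
\ll1+\frac{Y}{|I|\,\N\kq}\ll\frac{Y}{|I|X^{1/4}}
\]
pairs in $\mathcal I$. Hence Proposition \ref{prop:sieve} applies with $m\ll Y/(|I|X^{1/4})$.

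Within the class, $\Psi_\ell(t)$ is a function of $t$ alone. By the Cauchy--Schwarz inequality, the contribution of the class is
\[
\ll X^{1/2}\Bigg(\sum_{t\in\mO\cap\tau\Omega}\Big|\sum_{(\kl,\nu)\in\mathcal I}\gamma(\kl,\nu)\Phi_{\kl,\nu}(t)\Big|^2\Bigg)^{1/2}\ll\frac{XY}{|I|}\big(X^{-1/8}+X^{-2\eta}\big).
\]
Summing over the classes gives $O(X^{1-2\eta}Y)$. This proves \eqref{eqn:weyl}, and with it the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:divisor}}\label{sec:divisor}

In this section and the next, $o(1)$ refers to the limit $\min_{v\in S}|a_v|_v\to\infty$. Recall that $\Pi$ is the unit polydisc in $K_S$. By Lemma \ref{lem:count}(iii), we have $\#B(a)=(\vol\Pi+o(1))x$. Fix a constant $C\geq1$ such that
\begin{equation}\label{eqn:size}
1\leq|f(n)|\leq(Cx)^d\qquad(n\in B(a)).
\end{equation}

Put
\[
J=2d^2,\qquad M=J+3d,\qquad y=x^{1/M},\qquad\eta=\eta_J,\qquad\delta=\eta/M.
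\]
For $z\geq1$, write $[z]$ for the largest power of $2$ not exceeding $z$. Let $\mathcal M$ be the set of pairs $(\kp,\kl)$ such that $\kp$ is prime, $\kl$ is a product of $J$ distinct primes with norms in $(y,y^{1+1/J}]$, and
\begin{equation}\label{eqn:window}
x^{1+\delta}\leq[\N\kp][\N\kl]\leq x^{1+2\delta}.
\end{equation}
Let $r(n)$ be the number of pairs $(\kp,\kl)\in\mathcal M$ with $\kp\kl\mid f(n)$.

We split $\mathcal M$ into $O((\log x)^2)$ product sets according to the values of $X=[\N\kp]^{1/d}$ and $Y=[\N\kl]$. On a nonempty one,
\[
\tfrac12y^J\leq Y\leq y^{J+1},\qquad y^{3d-1}\leq X^d\leq2y^{3d+2\eta}.
\]
For large $x$, it follows that $y^{5/2}\leq X\leq y^{7/2}$ and that $\N\kp\leq y^{3d+1}\leq x^{1/2}$. Since $J\geq8$, the prime factors of $\kl$ have norms in $[X^{1/4},X^{1/2}]$. Using $D+1\leq d^2/2$, we also find that
\[
X^{D+1}\leq y^{7d^2/4}\leq Y,\qquad X^dY\leq xy^{2\eta}\leq xX^\eta.
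\]
The hypotheses of Theorem \ref{thm:bilinear} are thus satisfied. Choose a test function $W$ supported in $\Pi$, with $0\leq W\leq1$ and $\widehat W(0)\geq\frac34\vol\Pi$. Then
\begin{equation}\label{eqn:first}
\sum_{n\in B(a)}r(n)\geq\sum_{n\in\mO}W\Big(\frac na\Big)r(n)=\widehat W(0)\,x\sum_{(\kp,\kl)\in\mathcal M}\frac{\varrho(\kp)\varrho(\kl)}{\N(\kp\kl)}+o(x).
\end{equation}

For fixed $\kl$, the condition \eqref{eqn:window} places $\N\kp$ in an interval below $x^{1/2}$ whose endpoints have ratio $\asymp x^\delta$. By \eqref{eqn:mertens}, the sum of $\varrho(\kp)/\N\kp$ over this interval is at least $2\delta-o(1)$. By \eqref{eqn:mertens} and partial summation,
\[
\sum_\kl\frac{\varrho(\kl)}{\N\kl}=\frac{(\log(1+1/J))^J}{J!}+o(1)\geq\frac{1}{(J+1)^JJ!}-o(1).
\]
For large $x$, the left side of \eqref{eqn:first} is therefore at least $\delta(J+1)^{-J}\#B(a)/J!$.

On the other hand, \eqref{eqn:size} gives $|f(n)|<y^{dM+1}$ on $B(a)$. So $f(n)$ has at most $dM$ prime factors of norm greater than $y$, and $r(n)\leq(dM)^{J+1}/J!$. It follows that
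\[
\frac{\#\{n\in B(a)\colon r(n)>0\}}{\#B(a)}\geq\frac{\delta}{(J+1)^J(dM)^{J+1}}.
\]
For $d\geq2$, we have $J+1\leq M\leq d^4$ and $\eta=2^{-4d^2-4}\geq d^{-5d^2}$. Hence $\delta\geq d^{-6d^2}$, and the right side is at least
\[
d^{-6d^2}\cdot d^{-8d^2}\cdot d^{-10d^2-5}\geq d^{-26d^2}.
\]
Whenever $r(n)>0$, the ideal $\km=\kp\kl$ has the properties stated in the theorem. \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:norm}}\label{sec:main}

We first bound the contribution of the small primes, allowing a slightly larger set of primes for use in Corollary \ref{cor:norm}.

\begin{lemma}\label{lem:chebyshev}
Let $\mathcal P$ be a set of $O(x/\log x)$ prime ideals, and define
\[
\Lambda(n)=\frac1{\log x}\sum_{\kp\notin\mathcal P}v_\kp(f(n))\log\N\kp.
\]
Then $\E_{n\in B(a)}\Lambda(n)\geq d-1-o(1)$.
\end{lemma}

\begin{proof}
Fix $0<\eps<1$. By Lemma \ref{lem:count}(i), all but $O(1+\eps x)$ elements $n\in B(a)$ have $|n|_v\geq\eps|a_v|_v$ for every $v\in S$. Once all $|a_v|_v$ are large, these elements satisfy $|f(n)|\gg_\eps x^d$. Together with the lower bound in \eqref{eqn:size}, this shows that
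\[
\E_{n\in B(a)}\log|f(n)|\geq(d-O(\eps)-o(1))\log x.
\]
It remains to bound from above the sum
\begin{equation}\label{eqn:small}
\sum_{\kp\in\mathcal P}\ \sum_{\substack{j\geq1\\ \N\kp^j\leq(Cx)^d}}\#\{n\in B(a)\colon\kp^j\mid f(n)\}\log\N\kp.
\end{equation}
By Lemmas \ref{lem:count}(i) and \ref{lem:powers}, the finitely many primes that are not good contribute $O(x)$. For good $\kp$, the cardinality in \eqref{eqn:small} is $O(\varrho(\kp^j)(1+x/\N\kp^j))$. The terms with $\N\kp^j>x$ therefore contribute $O(\#\mathcal P\log x)=O(x)$, and the other terms with $j\geq2$ contribute $O(x)$.

By \eqref{eqn:mertens}, the terms with $j=1$ and $x^{1-\eps}<\N\kp\leq x$ contribute $O(\eps x\log x+x)$. If $j=1$ and $\N\kp\leq x^{1-\eps}$, then the cardinality is $(1+o(1))\varrho(\kp)\#B(a)/\N\kp$ by Lemma \ref{lem:count}(iii). Using \eqref{eqn:mertens} again, we conclude that \eqref{eqn:small} is at most $(1+O(\eps)+o(1))\#B(a)\log x$. Now let $\eps\to0$.
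\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal P=\{\kp\colon\N\kp\leq Cx\}$, and let $\Omega^+(n)$ be the number of prime factors of $f(n)$ outside $\mathcal P$, counted with multiplicity. By \eqref{eqn:size}, we have $\Omega^+(n)\leq d-1$ on $B(a)$. If $f(n)$ has a divisor $\km$ as in Theorem \ref{thm:divisor}, then $\N\km>Cx$ and all prime factors of $\km$ lie in $\mathcal P$, so $\Omega^+(n)\leq d-2$. With $\kappa=d^{-26d^2}$, we obtain
\[
\E_{n\in B(a)}\Omega^+(n)\leq d-1-\kappa.
\]

Let $\lambda$ be the proportion of $n\in B(a)$ with $P^+(f(n))>x^{1+c_d}$. For these $n$, we have $\Lambda(n)\leq d+o(1)$. For the others, $\Lambda(n)\leq(1+c_d)\Omega^+(n)$. Lemma \ref{lem:chebyshev} now gives
\begin{equation}\label{eqn:final}
d-1-o(1)\leq(1+c_d)(d-1-\kappa)+d\lambda.
\end{equation}
Thus $d\lambda\geq\kappa-dc_d-o(1)$. Since $c_d\leq\kappa/d^4$, we conclude that $\lambda\geq\kappa/(2d)\geq c_d$ once $\min_v|a_v|_v$ is large.
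\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norm}]
Let $S$ be the set of archimedean places. Take $a$ to be a small fixed positive multiple of $N$, so that every element of $B(a)$ has its coordinates in $[-N,N]$. Then $x\asymp N^r$, and $|f(n)|$ is the absolute value of the corresponding value of $F$.

Let $\mathcal P$ consist of the prime ideals above the rational primes $p\leq Cx$, so that $\#\mathcal P\ll x/\log x$. Then $x^{\Lambda(n)}$ is the part of the integer $|f(n)|$ composed of rational primes greater than $Cx$. Let $\Omega^+(n)$ now count these primes with multiplicity, and let $\lambda$ be the proportion of $n\in B(a)$ for which one of them exceeds $x^{1+c_d}$. The bounds for $\Omega^+$ in the preceding proof remain valid, and so does \eqref{eqn:final}. Hence $\lambda\geq c_d$. Finally, $x^{1+c_d}>N^{r(1+c_d/2)}$ for large $N$.
\end{proof}

\end{document}
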